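\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\overline{\mathbb B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The embedding problem, Fatou--Bieberbach domains, and the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n$ the polydisc $\D^n$ admits a proper holomorphic embedding into $\C^{n+1}$. This dimension is the smallest possible. For $n\ge2$ the best previous bound was the general one, $[3n/2]+1$, and embeddings in codimension one were known for certain small perturbations of the polydisc. We obtain the result from a Fatou--Bieberbach domain in $\C^{n+1}$ which meets a hyperplane exactly in a product of slit planes. We also embed $R\times\D^{n-1}$ properly into $\C^{n+1}$ for every Riemann surface $R$ which embeds properly into $\C^2$. The main tool, developed in \S\ref{sec:zigzag}, is a zig-zag deformation by high powers, applied to the factors of a composition of shears.

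\smallskip
\noindent\textbf{Keywords} Stein manifold, proper holomorphic embedding, polydisc, Fatou--Bieberbach domain, shear.

\smallskip
\noindent\textbf{MSC (2020):} 32H02; 32E30, 32M17, 32Q40.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every Stein manifold is biholomorphic to a closed complex submanifold of some Euclidean space, and it is a classical problem to find the least dimension of that space. Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sch} proved that $\C^{[3n/2]+1}$ suffices for all Stein manifolds of dimension $n\ge 2$. Examples of Forster \cite{Forster} show that this is optimal for the class as a whole. The obstruction in these examples is topological, so it says nothing about a contractible domain such as the polydisc $\D^n$, where $\D=\{\zeta\in\C\colon|\zeta|<1\}$. By Liouville's theorem, $\D^n$ does not embed properly into $\C^n$. The question is whether one more dimension is enough.

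For $n=1$ the answer is an observation of Kasahara and Nishino; see Stehl\'e \cite{Stehle}. A \emph{Fatou--Bieberbach domain} is a proper subdomain of $\C^N$ which is biholomorphic to $\C^N$. One intersects a suitable such domain in $\C^2$ with a line and applies the Riemann mapping theorem to a component of the intersection. In 1997 Globevnik \cite{Globevnik} showed that for every $n$ there are arbitrarily small perturbations of $\D^n$ which embed properly into $\C^{n+1}$. In the absence of a Riemann mapping theorem this gives no embedding of the polydisc itself. As far as we know, the question has remained open for every $n\ge2$, with no bound better than $[3n/2]+1$. We refer to \cite{Fsurvey} and \cite[Chapter 9]{Fbook} for surveys of the embedding problem.

The difficulty is thus to push the boundary of a given manifold to infinity without changing its complex structure. Alarc\'on and Forstneri\v c \cite{AF} overcame the same difficulty for null curves in $\C^3$ by deforming the boundary with terms of high frequency in alternating directions, together with the exposing of boundary points. In this paper we use a similar zig-zag procedure for automorphisms of the ambient space. Our main result is the following.

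\begin{theorem}\label{th:polydisc}
For every $n\ge1$ the polydisc $\D^n$ admits a proper holomorphic embedding into $\C^{n+1}$.
\end{theorem}

Every closed complex hypersurface in $\C^{n+1}$ is the zero set of an entire function, so we obtain the following corollary.

\begin{corollary}\label{co:dim}
The embedding dimension of $\D^n$ equals $n+1$. There is an entire function on $\C^{n+1}$ whose zero set is smooth and biholomorphic to $\D^n$.
\end{corollary}

Set $\R_+=[0,\infty)$ and $\Pi=\C\setminus\R_+$. The slit plane $\Pi$ is biholomorphic to $\D$, so Theorem \ref{th:polydisc} is a consequence of the next result.

\begin{theorem}\label{th:FB}
For every $n\ge1$ there is a Fatou--Bieberbach domain $\Omega\subset\C^{n+1}$ such that $\Omega\cap(\{0\}\times\C^n)=\{0\}\times\Pi^n$.
\end{theorem}

Theorem \ref{th:FB} is proved in \S\ref{sec:product} by adding one factor at a time. The induction can also be started from manifolds other than a point.

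\begin{theorem}\label{th:products}
Let $X\subset\C^N$ be either an algebraic submanifold of dimension less than $N$, or a smooth closed complex curve with $N=2$. Then $X\times\D^k$ admits a proper holomorphic embedding into $\C^{N+k}$ for every $k\ge1$.
\end{theorem}

For instance, every finitely connected planar domain $R$ embeds properly into $\C^2$ by a theorem of Wold \cite{Wold1}. Hence $R\times\D^{n-1}$ embeds properly into $\C^{n+1}$.

Let us recall the work on curves which is closest to ours. Globevnik and Stens{\o}nes \cite{GS} embedded planar domains into $\C^2$ by sequences of shears. Wold \cite{Wold1,Wold2}, building on Buzzard and Forstneri\v c \cite{BF}, showed how to push finitely many unbounded real curves out of a ball in $\C^2$. A compact part of the curves is moved by the Anders\'en--Lempert theory \cite{Andersen,AL,FR}, and the tails are then steered by a shear. Forstneri\v c and Wold \cite{FW} combined this with the exposing of points. Kutzschebauch and Wold \cite{KW} proved a Carleman theorem for automorphisms, which also requires control of shears along unbounded sets.

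Here is the idea of our proof. Let $X\subset\C^N$ be a closed submanifold. To embed $X\times\Pi$ into $\C^{N+1}$, we push the slit $X\times\R_+$ to infinity by automorphisms which preserve $N-1$ coordinates. In each two-dimensional fibre this is Wold's problem, but now it must be solved holomorphically in the parameters, for rays which branch as the parameters vary. In order to continue the induction we need more: a \emph{single} coordinate must become large on closed curves surrounding a given compact part of $\Pi$. Neither requirement can be met by general position once there are parameters.

We meet both as follows. The compact part of the slit is moved by a composition of polynomial shears, all of which fix one exposed point. As in \cite[\S1]{AF}, a high power $t^\nu$ times a small constant is negligible for $|t|\le1$ and dominant a little further out. We add such a term to every shear of the composition, in the direction of that shear. On the ray issuing from the exposed point the new term is positive. It therefore turns this ray into the corresponding ray for the next shear, and sends the far part into a cone which the next shear expands. The cones are those familiar from the dynamics of H\'enon maps \cite{FM}. This zig-zag controls the whole tail of the slit, and a large circle as well, uniformly in the parameters.

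The method relies on the product structure, and it does not apply to the ball.

\begin{problem}
Does the unit ball of $\C^n$, $n\ge2$, admit a proper holomorphic embedding into $\C^{n+1}$?
\end{problem}

\section{Preliminaries}\label{sec:prelim}

We denote by $|\cdot|$ the Euclidean norm and by $\|\cdot\|$ the maximum norm. We allow $\C^0=\{0\}$. For $k\ge1$ we let $\B_k$ be the closed ball of radius $k$ centered at the origin, and we set $\B_0=\emptyset$. The boundary of a set $W$ is $bW$. All automorphisms are holomorphic.

\subsection{Polynomial convexity}
The polynomial hull $\widehat K$ of a compact set $K\subset\C^N$ equals its hull with respect to entire functions. Hence polynomial convexity is preserved by automorphisms and by intersection with closed complex submanifolds. A polynomially convex set has a basis of polynomially convex compact neighborhoods. Functions holomorphic near it are uniform limits of polynomials on it, by the Oka--Weil theorem. In particular, its compact relatively open subsets are polynomially convex. Since $\R_+$ is connected and unbounded,
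\begin{equation}\label{eq:hullPi}
\widehat K\subset\Pi\quad\text{for every compact set }K\subset\Pi.
\end{equation}
We use Kallin's lemma in the following form; see \cite[Theorem 1.6.19]{Stout}.

\begin{lemma}\label{lem:Kallin}
Let $K_1,K_2\subset\C^N$ be compact polynomially convex sets and let $f$ be a polynomial. Assume that the hulls of $f(K_1)$ and $f(K_2)$ are disjoint, or that they meet in a single point $t$ which is a boundary point of both and for which $f^{-1}(t)\cap(K_1\cup K_2)$ is polynomially convex. Then $K_1\cup K_2$ is polynomially convex.
\end{lemma}

The next fact is also standard (compare \cite{F1999}).

\begin{lemma}\label{lem:hull}
Let $L\subset\C^N$ be a compact polynomially convex set, $A\subset\C^N$ a closed complex submanifold, and $B\subset A$ a compact set. Then the hull of $L\cup B$ is the union of $L$ and the hull of $(L\cap A)\cup B$.
\end{lemma}

\begin{proof}
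Let $Y$ be the hull of $L\cup B$. Given $x\notin L\cup A$, choose entire functions $f,g$ with $f(x)=g(x)=1$, $|f|<1$ on $L$, and $g=0$ on $A$. The functions $gf^\nu$ show that $x\notin Y$. Thus $Y\setminus L\subset A$, and the relative boundary of $Y\setminus L$ in $Y$ lies in $L\cap A$. By Rossi's local maximum principle \cite[\S2.1]{Stout}, the set $Y\setminus L$ lies in the hull of the union of $B$ and this relative boundary. The opposite inclusion is clear.
\end{proof}

\subsection{Sequences of automorphisms}
We need the push-out construction of Fatou--Bieberbach domains; see \cite{F1999} or \cite[\S4.4]{Fbook}.

\begin{lemma}\label{lem:pushout}
Let $\Phi_k$, $k\ge1$, be automorphisms of $\C^N$ such that $|\Phi_{k+1}-\Phi_k|<2^{-k}$ on $\Phi_k^{-1}(\B_k)$. Then the set $\Omega$ of points $x$ for which the sequence $\Phi_k(x)$ is bounded is a domain, and $\Phi_k$ converges locally uniformly on $\Omega$ to a biholomorphism $\Phi\colon\Omega\to\C^N$.
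\end{lemma}

\subsection{Admissible submanifolds}
The following property is carried along in our induction. It is a weak form of the existence of a projection which is almost proper in the sense of Bishop \cite{Bishop}.

\begin{definition}\label{def:adm}
A nonempty closed complex submanifold $X\subset\C^N$ is \emph{admissible} if for every compact set $L\subset\C^N$ there are an automorphism $(u,a)\colon\C^N\to\C^{N-1}\times\C$ and a compact set $C\subset X$ such that $\|u\|<1$ on $L$, and $C$ is a relatively open subset of $X\cap\{\|u\|\le1\}$ containing $X\cap L$.
\end{definition}

\begin{remark}\label{rem:alg}
An algebraic submanifold $X\subset\C^N$ of dimension less than $N$ is admissible. Indeed, there is a linear projection $u\colon\C^N\to\C^{N-1}$ which is proper on $X$. We multiply it by a small constant and take $C=X\cap\{\|u\|\le1\}$. This includes the case $X=\{0\}\subset\C$.
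\end{remark}

\section{The zig-zag procedure for shears}\label{sec:zigzag}

In this section we develop our main tool, Theorem \ref{th:zigzag}. Lemma \ref{lem:one} treats a single shear and Lemma \ref{lem:many} a composition of shears. In \S\ref{ss:rays} we apply them to a family of rays.

Fix $m\ge0$ and let $Q=\{u\in\C^m\colon\|u\|\le1\}$. Points of $\C^{m+2}$ are written as $(u,z)$ with $z=(a,\zeta)\in\C^2$. An automorphism is \emph{vertical} if it preserves $u$. Set
\[
p=(0,1)\in\C^2,\qquad \ell_c(z)=\zeta+ca\quad(0\le c\le1).
\]
Thus $\ell_c(p)=1$ for all $c$. A \emph{pinned shear of slope $c$} is an automorphism
\begin{equation}\label{eq:shear}
\sigma(u,z)=\bigl(u,\;z+f(u,\ell_c(z))\,v\bigr),
\end{equation}
where $v\ne0$, $\ell_c(v)=0$, and $f$ is a polynomial with $f(u,1)=0$ for all $u$. It fixes the points $(u,p)$. The identity is a pinned shear of every slope.

For $c\ne c'$ the forms $\ell_c,\ell_{c'}$ are coordinates on $\C^2$. We define the \emph{escape set}
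\[
E(c,c')=\bigl\{\ell_c=1,\ \ell_{c'}\in[1,\infty)\bigr\}\ \cup\ \bigl\{|\ell_{c'}|\ge\max(2,|\ell_c|)\bigr\}\subset\C^2 .
\]
We call its first part the \emph{ray} and its second part the \emph{cone}. If $U\subset\C^{m+2}$ is an open set containing $Q\times E(c,c')$, then there is an $\eta\in(0,1)$ such that
\begin{equation}\label{eq:tube}
Q\times\bigl\{|\ell_c-1|\le\eta,\ \dist(\ell_{c'},[1,\infty))\le\eta\bigr\}\subset U .
\end{equation}
Indeed, the points of this set with $|\ell_{c'}|\ge2$ lie over the cone, and for the others the inclusion follows by compactness.

\subsection{A single shear}

\begin{lemma}\label{lem:one}
Let $c_-,c,c_+\in[0,1]$ with $c_-\ne c\ne c_+$. Let $\sigma$ be a pinned shear \eqref{eq:shear} of slope $c$, written so that $\ell_{c_+}(v)=1$. Let $U$ be an open set containing $Q\times E(c,c_+)$, and let $\epsilon>0$. Then for all large $\nu$ the automorphism
\begin{equation}\label{eq:tilde}
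\tilde\sigma(u,z)=\Bigl(u,\;z+\bigl(f(u,\ell_c(z))+\epsilon\,\ell_c(z)^\nu\bigr)v\Bigr)
\end{equation}
maps $Q\times E(c_-,c)$ into $U$.
\end{lemma}

\begin{proof}
We have $\ell_{c_+}=\alpha\ell_{c_-}+(1-\alpha)\ell_c$ for some $\alpha\in\R$. Use the coordinates $(s,t)=(\ell_{c_-},\ell_c)$ in the source and $(\ell_c,\ell_{c_+})$ in the target. Then $\tilde\sigma(u,s,t)=(u,t,t')$, where
\[
t'=\alpha s+(1-\alpha)t+f(u,t)+\epsilon t^\nu .
\]
Let $\eta$ satisfy \eqref{eq:tube} for the pair $(c,c_+)$. Since $f(u,1)=0$, there is an $\eta'\in(0,\eta]$ such that
\[
|(1-\alpha)(t-1)+f(u,t)|\le\eta\qquad\text{for }u\in Q,\ |t-1|\le\eta'.
\]
Consider first a point of the ray with $s=1$ and $1\le t\le1+\eta'$. Then $t'$ is within $\eta$ of the real number $1+\epsilon t^\nu\ge1$. By \eqref{eq:tube} the image lies in $U$, whatever the value of $\nu$.

All other points of $E(c_-,c)$ satisfy $|t|\ge1+\eta'$ and $|s|\le|t|$. There are constants $M$ and $d\ge1$ such that $|t'-\epsilon t^\nu|\le M|t|^d$ at these points for all $u\in Q$. Hence, for large $\nu$,
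\[
|t'|\ge\bigl(\epsilon(1+\eta')^{\nu-d}-M\bigr)|t|^d\ge2|t| .
\]
The image then lies over the cone of $E(c,c_+)$, and so it belongs to $U$.
\end{proof}

\subsection{Compositions of shears}

\begin{lemma}\label{lem:many}
Let $\sigma_1,\dots,\sigma_k$ be pinned shears. Set $\tau_0=\id$ and $\tau_j=\sigma_j\circ\dots\circ\sigma_1$. Let $Y\subset Q\times\C^2$ be a compact set such that
\begin{equation}\label{eq:exposed}
|\ell_c\circ\tau_j|\le1\ \text{ on }Y\qquad\text{for all }c\in[0,1],\ j=0,\dots,k.
\end{equation}
Then for every $\epsilon>0$ there are a vertical automorphism $\tau$ and a number $c\in(0,1]$ such that $|\tau-\tau_k|<\epsilon$ on $Y$ and $|\zeta\circ\tau|>1/2$ on $Q\times E(0,c)$.
\end{lemma}

\begin{proof}
Let $c_j$ be the slope of $\sigma_j$, and set $c_0=c_{k+1}=0$. After inserting identity maps with suitable slopes, we may assume that $c_j\ne c_{j+1}$ for $j=0,\dots,k$. We choose $\tilde\sigma_k,\tilde\sigma_{k-1},\dots,\tilde\sigma_1$ of the form \eqref{eq:tilde}, in this order. Write $\chi_{k+1}=\id$ and $\chi_j=\tilde\sigma_k\circ\dots\circ\tilde\sigma_j$. We will ensure that
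\begin{enumerate}[\rm (a$_j$)]
\item $|\zeta\circ\chi_j|>1/2$ on $Q\times E(c_{j-1},c_j)$, for $j\le k+1$;
\item $|\chi_j\circ\tau_{j-1}-\chi_{j+1}\circ\tau_j|<\epsilon/k$ on $Y$, for $j\le k$.
\end{enumerate}
Condition (a$_{k+1}$) holds because $\ell_{c_{k+1}}=\zeta$.

Suppose that $\chi_{j+1}$ has been chosen. Let $v_j$ be the direction of $\sigma_j$, normalized by $\ell_{c_{j+1}}(v_j)=1$, and let $\epsilon_j$ be the coefficient of the new term in $\tilde\sigma_j$. By \eqref{eq:exposed} we have $|\tilde\sigma_j\circ\tau_{j-1}-\tau_j|\le\epsilon_j|v_j|$ on $Y$ for every exponent $\nu$. Since $\chi_{j+1}$ is uniformly continuous near $\tau_j(Y)$, we can fix $\epsilon_j>0$ so that (b$_j$) holds for every $\nu$. We then choose $\nu$ by Lemma \ref{lem:one}, applied to $U=\{|\zeta\circ\chi_{j+1}|>1/2\}$. This gives (a$_j$).

The map $\tau=\chi_1$ and the number $c=c_1$ have the required properties, by (a$_1$) and by summing the inequalities (b$_j$).
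\end{proof}

\subsection{Pushing a family of rays}\label{ss:rays}
We fix the following notation:
\[
\delta=\tfrac1{20},\qquad \Delta=Q\times\{|a|\le\delta,\ |\zeta|\le\delta\},\qquad \Lambda=[0,2]\cup\{\zeta\in\C\colon|\zeta|=2\}.
\]

\begin{theorem}\label{th:zigzag}
Let $X\subset\C^{m+1}$ be a closed complex submanifold, and let $C$ be a compact polynomially convex subset of $X\cap\{\|u\|\le1,\ |a|\le\delta\}$. Let $L\subset\Delta$ be a compact polynomially convex set disjoint from $X\times\R_+$. Then for every $\epsilon>0$ there is a vertical automorphism $\psi$ of $\C^{m+2}$ with the following properties:
\begin{enumerate}[\it i)]
\item $|\psi-\id|<\epsilon$ on $L$.
\item $\psi(C\times\R_+)\cap\Delta=\emptyset$.
\item $|\zeta\circ\psi|>2\delta$ on $C\times\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
We assume that $\epsilon<1/30$ and prove {\it i)} with $3\epsilon$ in place of $\epsilon$. Let $e$ be the unit vector in the $\zeta$ direction.

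\smallskip
\noindent\emph{Step 1: Attaching an exposed point.}
Consider the compact sets
\[
V=\Bigl\{(a,\zeta)\colon \zeta\in[\tfrac14,1],\ |a|\le\tfrac{1-\zeta}2\Bigr\},\qquad
\Sigma=\bigl(C\times[0,\tfrac14]\bigr)\cup(Q\times V).
\]
The set $V$ is convex and has its vertex at $p$. For $0\le t\le1/5$ let $L_t=L-te$. We claim that
\begin{equation}\label{eq:convex}
L_t\cap\Sigma=\emptyset\quad\text{and}\quad L_t\cup\Sigma\text{ is polynomially convex.}
\end{equation}
Since $X\times\R_+$ is mapped into itself by translation by $te$, the set $L_t$ is disjoint from $X\times\R_+$. Moreover $\re\zeta\le\delta<1/4$ on $L_t$. This gives the first assertion.

The set $L_t\cap(X\times\C)$ is polynomially convex, and its image under $\zeta$ is a compact subset of $\Pi$. By \eqref{eq:hullPi} and Lemma \ref{lem:Kallin}, its union with $C\times[0,\frac14]$ is polynomially convex. Lemma \ref{lem:hull} then shows that $K_1=L_t\cup(C\times[0,\frac14])$ is polynomially convex. Let $K_2=Q\times V$. The hull of $\zeta(K_1)$ lies in $\{|\zeta+t|\le\delta\}\cup[0,\frac14]$, which meets $\zeta(K_2)=[\frac14,1]$ only at $\frac14$. The part of $K_1\cup K_2$ over this point is the convex set $Q\times\{|a|\le\frac38\}\times\{\frac14\}$. A second application of Lemma \ref{lem:Kallin} proves \eqref{eq:convex}.

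\smallskip
\noindent\emph{Step 2: Moving $L$ away from $\Sigma$.}
We construct pinned shears $\sigma_1,\dots,\sigma_k$ whose partial compositions $\tau_j$ satisfy the following conditions:
\begin{enumerate}[\rm (a1)]
\item $|\tau_j(u,z)-(u,z)|\le\epsilon|z-p|$ for all $(u,z)\in\Sigma$ and all $j$.
\item For every $j$ there is a $t\in[0,\frac15]$ such that $|\tau_j-(\id-te)|\le\epsilon$ on $L$. For $j=k$ one can take $t=\frac15$.
\end{enumerate}
This is the Anders\'en--Lempert construction with parameters \cite{Andersen,FR,Kutz}. We give the details because we need the intermediate maps and the fixed point.

For $Y\subset Q\times\C^2$ let $Y(r)$ be the set of points of $Q\times\C^2$ at distance at most $r$ from $Y$. By \eqref{eq:convex} and compactness of $[0,\frac15]$, there are a number $r\in(0,1)$ and a partition $0=t_0<\dots<t_q=\frac15$ with the following property. For every $i$ there is a polynomially convex set which is the disjoint union of a compact neighborhood of $\Sigma(2r)$ and a compact neighborhood of the union of the sets $L_t(2r)$, $t\in[t_{i-1},t_i]$.

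To a holomorphic function $H$ we associate the vector field
\[
\xi_H=\frac{\partial H}{\partial\zeta}\,\frac{\partial}{\partial a}-\frac{\partial H}{\partial a}\,\frac{\partial}{\partial\zeta}.
\]
The function $H=a$ gives the constant field $-e$. Set $\eta=\epsilon r$. Approximate the function which equals $0$ on the first of the two neighborhoods and $a$ on the second. By the Oka--Weil theorem and the Cauchy estimates we obtain a polynomial $H_i$ such that
\begin{equation}\label{eq:fields}
|\xi_{H_i}|<2\eta\ \text{ on }\Sigma(2r),\qquad |\xi_{H_i}+e|<2\eta\ \text{ on }L_t(2r),\quad t\in[t_{i-1},t_i].
\end{equation}
We may assume that $H_i$ vanishes to second order at $z=p$ for every $u$. To see this, first obtain \eqref{eq:fields} with $\eta$ in place of $2\eta$, and then subtract from $H_i$ its Taylor polynomial of degree one in $z$ at $p$. This changes the field by the vector $\xi_{H_i}(u,p)$, which has norm less than $\eta$ for $u\in Q$ because $(u,p)\in\Sigma$.

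Let $\phi_t$ be the flow of the field which equals $\xi_{H_i}$ for $t\in(t_{i-1},t_i)$. It preserves $u$. By \eqref{eq:fields} it exists on $\Sigma(r)\cup L$ for $0\le t\le\frac15$, and
\[
|\phi_t-\id|\le\eta/2\ \text{ on }\Sigma(r),\qquad|\phi_t-(\id-te)|\le\eta/2\ \text{ on }L .
\]
The polynomials $(\ell_c-1)^d=(\zeta-1+ca)^d$, $c\in[0,1]$, span the homogeneous polynomials of degree $d$ in $(a,\zeta-1)$. Hence $H_i$ is a finite sum of terms $g(u)(\ell_c-1)^d$ with $d\ge2$ and $g$ a polynomial. The field of such a term is
\[
d\,g(u)(\ell_c-1)^{d-1}\Bigl(\frac{\partial}{\partial a}-c\,\frac{\partial}{\partial\zeta}\Bigr),
\]
and its flow consists of pinned shears of slope $c$.

Now subdivide the intervals $[t_{i-1},t_i]$ finely. On each small interval, replace the flow of $\xi_{H_i}$ by the composition of the flows of its summands. As the mesh tends to zero, the resulting products converge to $\phi_t$ uniformly on $\Sigma(r)\cup L$ and uniformly in $t$; this is the product formula for flows \cite[\S4.8]{Fbook}. The individual factors tend to the identity uniformly on compact sets. We thus obtain pinned shears such that every $\tau_j$ is within $\eta/2$ of some $\phi_t$ on $\Sigma(r)\cup L$, with $t=\frac15$ for $j=k$. This gives (a2), as well as $|\tau_j-\id|\le\epsilon r$ on $\Sigma(r)$. For $|z-p|\ge r$ the last inequality implies (a1). For $|z-p|<r$ we apply the Schwarz lemma to $\tau_j-\id$, which vanishes at the center of the ball $\{u\}\times\{|z-p|\le r\}\subset\Sigma(r)$.

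\smallskip
\noindent\emph{Step 3: The zig-zag.}
We check \eqref{eq:exposed} for $Y=L\cup\Sigma$, using $|\ell_c(w)|\le2|w|$. On $L$ we have $|\ell_c\circ\tau_j|\le2\delta+\frac15+2\epsilon<1$. On $C\times[0,\frac14]$ we have $|\ell_c\circ\tau_j|\le\delta+\frac14+4\epsilon<1$. On $Q\times V$ we have $|z-p|\le\frac32(1-\zeta)$, so (a1) gives
\[
|\ell_c\circ\tau_j|\le\zeta+\tfrac12(1-\zeta)+3\epsilon(1-\zeta)\le1 .
\]
Let $\tau$ and $c\in(0,1]$ be given by Lemma \ref{lem:many}, and set
\[
\Theta=\tau+\tfrac15e,\qquad U=\{|\zeta\circ\Theta|>2\delta\}.
\]
Then $|\Theta-\id|<2\epsilon$ on $L$. On $\Sigma$ we have $\re(\zeta\circ\Theta)\ge\frac15-3\epsilon>2\delta$, and on $Q\times E(0,c)$ we have $|\zeta\circ\Theta|>\frac12-\frac15>2\delta$. Therefore
\begin{equation}\label{eq:U}
\Sigma\cup\bigl(Q\times E(0,c)\bigr)\subset U,\qquad\Theta(U)\cap\Delta=\emptyset .
\end{equation}

\smallskip
\noindent\emph{Step 4: Leading the rays through the exposed point.}
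Choose $\rho\ge2$ such that $|\zeta|\le\rho$ on $\Theta^{-1}(\Delta)$. By \eqref{eq:U} and \eqref{eq:tube} there is a number $\lambda\in(0,\delta)$ such that $U$ contains
\begin{enumerate}[\rm (b1)]
\item all points $(u,a+a',\zeta)$ with $(u,a,\zeta)\in\Sigma$ and $|a'|\le3\lambda$;
\item all points with $u\in Q$, $\zeta\in[1,1+\lambda]$, and $\dist(a,\R_+)\le2\lambda$;
\item all points with $u\in Q$, $|\zeta|\le\rho$, and $|a|\ge2\rho/c$.
\end{enumerate}
The points in (b3) lie over the cone of $E(0,c)$.

Define a positive continuous function $g_0$ on $\{|\zeta|\le\frac14\}\cup[\frac14,\rho]$ by setting $g_0=1$ on the disc and
\[
g_0(\zeta)=\min\Bigl\{1,\ \delta^{-1}\max\bigl\{\tfrac{1-\zeta}2,\lambda\bigr\}\Bigr\},\qquad\zeta\in[\tfrac14,\rho].
\]
Let $0<\gamma\le\lambda$. Mergelyan's theorem, applied to $\log g_0$, gives a polynomial $g$ with $|\exp g-g_0|<\gamma$ on this set. Consider the vertical automorphism
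\[
\kappa(u,a,\zeta)=(u,\tilde a,\zeta),\qquad\tilde a=a\exp g(\zeta)+\gamma\,\zeta^\nu .
\]
For every $\nu$ we have $|\kappa-\id|\le2\gamma$ on $L$. We fix $\gamma$, and with it $g$, so that $\psi=\Theta\circ\kappa$ satisfies $|\psi-\id|<3\epsilon$ on $L$ for every $\nu$.

Let $(u,a)\in C$, so that $|a|\le\delta$. We show that $\kappa(u,a,\zeta)\in U$ in each of the following cases.
\begin{itemize}
\item If $\zeta\in[0,\frac14]$, then $|\tilde a-a|\le2\lambda$, and (b1) applies.
\item If $\zeta\in[\frac14,1]$, then $|\tilde a|\le\frac{1-\zeta}2+3\lambda$, and (b1) applies.
\item If $\zeta\in[1,1+\lambda]$, then $|\tilde a-\gamma\zeta^\nu|\le2\lambda$, and (b2) applies.
\item If $1+\lambda\le|\zeta|\le\rho$, then $|\tilde a|\ge\gamma(1+\lambda)^\nu-\delta\max_{|\zeta|\le\rho}|\exp g|$. We fix $\nu$ so large that (b3) applies.
\end{itemize}
Thus $\kappa$ maps $C\times([0,\rho]\cup\Lambda)$ into $U$. This proves {\it iii)}, and by \eqref{eq:U} it also proves that $\psi(C\times[0,\rho])$ misses $\Delta$. Finally, $\kappa$ preserves $\zeta$, so $\kappa(C\times(\rho,\infty))$ misses $\Theta^{-1}(\Delta)$. This completes the proof of {\it ii)}.
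\end{proof}

\section{Products with a disc}\label{sec:product}

In this section we prove Theorems \ref{th:polydisc} and \ref{th:FB}. They follow from the next, more precise, result.

\begin{theorem}\label{th:main}
Let $X\subset\C^N$ be an admissible submanifold. There are a domain $\Omega\subset\C^{N+1}$ and a biholomorphism $\Phi\colon\Omega\to\C^{N+1}$ such that
\[
\Omega\cap(X\times\C)=X\times\Pi,
\]
and such that the closed submanifold $\Phi(X\times\Pi)\subset\C^{N+1}$ is admissible.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{th:polydisc} and \ref{th:FB} assuming Theorem \ref{th:main}]
We construct domains $\Omega_n\subset\C^{n+1}$ and biholomorphisms $\Psi_n\colon\Omega_n\to\C^{n+1}$ such that $\Omega_n\cap(\{0\}\times\C^n)=\{0\}\times\Pi^n$ and $X_n=\Psi_n(\{0\}\times\Pi^n)$ is admissible. For $n=0$ take $\Omega_0=\C$ and $\Psi_0=\id$; see Remark \ref{rem:alg}. Given $\Omega_n$ and $\Psi_n$, let $\Omega$ and $\Phi$ be provided by Theorem \ref{th:main} for $X_n$. Then
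\[
\Omega_{n+1}=(\Psi_n\times\id)^{-1}(\Omega)\subset\Omega_n\times\C,\qquad\Psi_{n+1}=\Phi\circ(\Psi_n\times\id)
\]
have the required properties. This proves Theorem \ref{th:FB}. The set $X_n$ is a closed submanifold of $\C^{n+1}$ biholomorphic to $\Pi^n\cong\D^n$, which proves Theorem \ref{th:polydisc}.
\end{proof}

We obtain Theorem \ref{th:main} by iterating the following lemma. Conditions (L1) and (L2) give properness, and (L3) and (L4) give admissibility.

\begin{lemma}\label{lem:main}
Let $X\subset\C^N$ be admissible and set $S=X\times\R_+$. Let $L\subset L'$ be compact sets in $\C^{N+1}$, where $L$ is polynomially convex and disjoint from $S$. For every $\epsilon>0$ there are an automorphism $\theta$ of $\C^{N+1}$, an automorphism $(\pi,\pi')\colon\C^{N+1}\to\C^N\times\C$, and a relatively compact open subset $W$ of $X\times\Pi$ with the following properties:
\begin{enumerate}[\rm (L1)]
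\item $|\theta-\id|<\epsilon$ on $L$.
\item $\theta(S)\cap L'=\emptyset$.
\item $\|\pi\|<1$ on $L'$, and $L\cap(X\times\C)\subset W$.
\item $\|\pi\circ\theta\|>1$ on the boundary $bW$ of $W$ in $X\times\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main} assuming Lemma \ref{lem:main}]
Set $\Phi_0=\id$ and $\epsilon_0=1$. We construct automorphisms $\Phi_k$ and $(u_k,a_k)\colon\C^{N+1}\to\C^N\times\C$, compact sets $K_k$ exhausting $X\times\Pi$, open sets $W_k\Subset X\times\Pi$, and numbers $\epsilon_k>0$, such that the following hold for all $k\ge0$:
\begin{enumerate}[\rm (a$_k$)]
\item $\Phi_k(S)\cap\B_k=\emptyset$.
\item $|\Phi_{k+1}-\Phi_k|<\epsilon_k$ on $\Phi_k^{-1}(\B_k)\cup K_k$.
\item $\|u_k\|<1$ on $\B_{k+1}$, and $K_k\subset W_k$.
\item $\overline W_k\subset K_{k+1}$ and $\epsilon_{k+1}\le\epsilon_k/2$.
\item Every map $G\colon bW_k\to\C^{N+1}$ with $|G-\Phi_{k+1}|\le2\epsilon_{k+1}$ satisfies $\|u_k\circ G\|>1$.
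\end{enumerate}
Let $K_0$ be a point of $X\times\Pi$. Condition (a$_0$) is void. Suppose that $\Phi_k$, $K_k$, and $\epsilon_k$ have been chosen and that (a$_k$) holds. The set $\Phi_k^{-1}(\B_k)$ is polynomially convex and disjoint from $S$. Let $L$ be the hull of $\Phi_k^{-1}(\B_k)\cup K_k$. Lemma \ref{lem:hull}, applied with $A=X\times\C$, and \eqref{eq:hullPi} show that $L\cap S=\emptyset$.

Apply Lemma \ref{lem:main} to $L$ and $L'=L\cup\Phi_k^{-1}(\B_{k+1})$, and set
\[
\Phi_{k+1}=\Phi_k\circ\theta,\qquad(u_k,a_k)=(\pi,\pi')\circ\Phi_k^{-1},\qquad W_k=W .
\]
If $\epsilon$ is small enough, (L1) gives (b$_k$). Conditions (L2) and (L3) give (a$_{k+1}$) and (c$_k$). By (L4) we have $\|u_k\circ\Phi_{k+1}\|>1$ on the compact set $bW_k$, so (e$_k$) holds for small $\epsilon_{k+1}\le\epsilon_k/2$. Finally, choose a compact set $K_{k+1}\subset X\times\Pi$ containing $\overline W_k$ and the $(k+1)$-st term of a fixed exhaustion of $X\times\Pi$. This completes the induction.

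Let $\Phi\colon\Omega\to\C^{N+1}$ be given by Lemma \ref{lem:pushout}. By (a$_k$) the sequence $\Phi_k(x)$ is unbounded for $x\in S$, so $\Omega\cap S=\emptyset$. By (b$_k$) and (d$_k$) it converges on each $K_k$, and
\begin{equation}\label{eq:limit}
|\Phi-\Phi_k|\le2\epsilon_k\quad\text{on }K_k .
\end{equation}
Hence $\Omega\cap(X\times\C)=X\times\Pi$. This set is closed in $\Omega$, so $Y=\Phi(X\times\Pi)$ is a closed submanifold of $\C^{N+1}$.

It remains to see that $Y$ is admissible. Let $K\subset\C^{N+1}$ be compact. For large $k$ we have $K\subset\B_{k+1}$ and $\Phi^{-1}(K\cap Y)\subset K_k$. By (c$_k$), $\|u_k\|<1$ on $K$ and $K\cap Y\subset\Phi(W_k)$. By (d$_k$), (e$_k$), and \eqref{eq:limit}, we have $\|u_k\circ\Phi\|>1$ on $bW_k$. Therefore
\[
C=\Phi(\overline W_k)\cap\{\|u_k\|\le1\}=\Phi(W_k)\cap\{\|u_k\|\le1\}
\]
is compact, is relatively open in $Y\cap\{\|u_k\|\le1\}$, and contains $K\cap Y$.
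\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
We proceed in three steps.

\smallskip
\noindent\emph{Step 1: Pushing the slit over a compact part of $X$.}
Let $B\subset\C^N$ be a closed ball containing the projection of $L'$. Let $(u,a)$ and $C$ be given by Definition \ref{def:adm} for the set $B$. We use $(u,a,\zeta)$ as coordinates on $\C^{N+1}$, where $\zeta$ is the last of the original coordinates, and we adopt the notation of \S\ref{sec:zigzag} with $m=N-1$. After multiplying $a$ and $\zeta$ by small positive constants, we may assume that $|a|<\delta$ on $B\cup C$ and $|\zeta|<\delta$ on $L'$. These changes preserve polynomial convexity and the form of $S$. Since $\epsilon$ is arbitrary, it suffices to prove (L1) in the new coordinates. We now have $L'\subset\Delta$.

For $A\ge\delta$ the set
\[
X_A=X\cap\{\|u\|\le1,\ |a|\le A\}
\]
is polynomially convex, and $C$ is a compact relatively open subset of it. Hence $C$ is polynomially convex. Let $\psi$ be given by Theorem \ref{th:zigzag}, with $|\psi-\id|<\epsilon$ on $L$. The compact set $T=\psi^{-1}(\Delta)$ lies in $Q\times\C^2$ and is disjoint from the closed set $C\times\R_+$.

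\smallskip
\noindent\emph{Step 2: Pushing the rest of the slit.}
Choose $A\ge\delta$ such that $|a|\le A$ and $|\zeta|\le A$ on $T$. The set $C'=X_A\setminus C$ is compact. It is disjoint from $B\cup C$, because $X\cap B\subset C$. By Lemma \ref{lem:hull} the set $B\cup X_A=(B\cup C)\cup C'$ is polynomially convex. The Oka--Weil theorem gives a polynomial $h(u,a)$ which is as small as we please on $B\cup C$ and satisfies $\re h>A$ on $C'$. Set
\[
\beta(u,a,\zeta)=(u,a,\zeta+h(u,a)),\qquad\theta=\psi\circ\beta .
\]
If $h$ is small enough on $B\cup C$, then (L1) holds, the set $\beta(C\times\R_+)$ is disjoint from $T$, and by Theorem \ref{th:zigzag}-{\it iii)}
\begin{equation}\label{eq:wall}
|\zeta\circ\theta|>2\delta\quad\text{on }C\times\Lambda .
\end{equation}
On $\beta(C'\times\R_+)$ we have $\re\zeta>A$, so this set misses $T$. At the remaining points of $S$ we have $\|u\|>1$ or $|a|>A$. Since $\beta$ preserves $u$ and $a$, their images miss $T$ as well. Thus $\theta(S)\cap\Delta=\emptyset$, which proves (L2).

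\smallskip
\noindent\emph{Step 3: Choosing $\pi$ and $W$.}
Choose $r\in(0,1)$ such that $\|u\|<r$ on $B$, and set
\[
\pi=\Bigl(\frac ur,\frac\zeta{2\delta}\Bigr),\qquad\pi'=a .
\]
Then $\|\pi\|<1$ on $L'$. The set $C^\circ=C\cap\{\|u\|<1\}$ is open in $X$ and contains $X\cap B$. Its closure lies in $C$, and $\|u\|=1$ on its boundary. For small $\eta>0$ let
\[
D=\{\zeta\in\C\colon|\zeta|<2,\ \dist(\zeta,\R_+)>\eta\},\qquad W=C^\circ\times D .
\]
The image of $L\cap(X\times\C)$ under $\zeta$ is a compact subset of $\Pi\cap\{|\zeta|<\delta\}$. So it lies in $D$ when $\eta$ is small, and this proves (L3).

On $bC^\circ\times\overline D$ we have $\|\pi\circ\theta\|\ge1/r>1$, since $\theta$ preserves $u$. Every point of $bD$ is within $\eta$ of $\Lambda$. Hence, for small $\eta$, \eqref{eq:wall} gives $\|\pi\circ\theta\|>1$ on $C\times bD$. These two sets cover $bW$, so (L4) holds.
\end{proof}

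\section{Products with a complex curve}\label{sec:curves}

By repeated application of Theorem \ref{th:main}, the manifold $X\times\D^k$ embeds properly into $\C^{N+k}$ whenever $X\subset\C^N$ is admissible. In view of Remark \ref{rem:alg}, Theorem \ref{th:products} is therefore a consequence of the following result.

\begin{theorem}\label{th:curve}
Every smooth closed complex curve $X\subset\C^2$ is admissible.
\end{theorem}

\begin{proof}
Let $L\subset\C^2$ be compact. After a dilation we may assume that $L\subset\{|x|<1,\ |y|<1\}$. Choose an open set $W\Subset X$ with smooth boundary $\Gamma$ which contains $X\cap\{|x|\le3,\ |y|\le3\}$. It suffices to find a polynomial $P$ such that
\begin{equation}\label{eq:P}
|P(x)|<1\ \text{ for }|x|\le1,\qquad|y+P(x)|>2\ \text{ on }\Gamma .
\end{equation}
Indeed, the functions $u=(y+P(x))/2$ and $a=x$ and the set $C=\overline W\cap\{|u|\le1\}$ then satisfy Definition \ref{def:adm}.

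By Sard's theorem, after replacing $x$ by $x+\lambda y$ for a generic small $\lambda\in\C$, we may assume that $x|_\Gamma$ is an immersion with finitely many multiple points. Choose a regular value $r\in(1,2)$ of $|x|$ on $\Gamma$ such that none of these points lies over the circle $|x|=r$. For small $\eta\in(0,\frac12)$ the set $\Gamma\cap\{r\le|x|\le r+2\eta\}$ consists of finitely many arcs $\Gamma_i$. Each is parametrized by $t=|x|\in[r,r+2\eta]$, and their projections $x(\Gamma_i)$ are pairwise disjoint. Let $C_0$ be a bound for $|d\arg x/dt|$ on these arcs. Note that $|y|>3$ on $\Gamma\cap\{|x|\le r+2\eta\}$.

Let $M\ge4$ be a constant to be fixed below. Let $\mu(t)\ge0$ be a continuous function with $\mu(r)=0$ and $\mu(t)=M$ for $t\ge r+\eta$. By Mergelyan's theorem there is a polynomial $P_0$ with $|P_0|<\frac12$ for $|x|\le r$ and $|P_0(x)-\mu(t)y|<\frac12$ on every $\Gamma_i$. The function $w=y+P_0(x)$ satisfies $|w|>\frac52$ on $\Gamma\cap\{|x|\le r+\eta\}$, and $|w|\ge M$ on the arcs $\Gamma_i'=\Gamma_i\cap\{t\ge r+\eta\}$. Set
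\[
P(x)=P_0(x)+\tfrac12\,\omega\Bigl(\frac x{r+\eta}\Bigr)^\nu,\qquad|\omega|=1 .
\]
For large $\nu$ and every $\omega$, the inequalities \eqref{eq:P} hold except possibly on the arcs $\Gamma_i'$.

On $\Gamma'_i$ consider the function $g=\frac1{2w}\bigl(\frac x{r+\eta}\bigr)^\nu$. For large $\nu$ we have
\[
\frac{d}{dt}\log|g|\ge\frac\nu4,\qquad\Bigl|\frac d{dt}\arg g\Bigr|\le(C_0+1)\nu .
\]
If $|y+P(x)|\le2$ at a point of $\Gamma_i'$, then $|1+\omega g|\le2/M$ there, and hence $|\log(-\omega g)|\le4/M$. The values of $t$ with $\bigl|\log|g|\bigr|\le4/M$ form an interval of length at most $32/(\nu M)$. On this interval $\arg g$ varies by at most $32(C_0+1)/M$. Hence the values of $\omega$ for which \eqref{eq:P} fails on $\Gamma_i'$ lie in an arc of length at most $(32C_0+40)/M$. Neither $C_0$ nor the number of arcs $\Gamma_i'$ depends on $M$. We fix $M$ so large that the sum of these lengths is less than $2\pi$, then $P_0$ and $\nu$, and finally a value of $\omega$ outside the exceptional arcs. This gives \eqref{eq:P}.
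\end{proof}

\end{document}
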